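\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Sym}{{\mathcal S}}
\newcommand{\Her}{{\mathcal H}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\sL}{{\mathsf L}}
\newcommand{\sB}{{\mathsf B}}
\newcommand{\sbb}{{\mathsf b}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Obstacle Problems for Concave Operators]{The Failure of Caffarelli's Dichotomy in the Obstacle Problem for Concave Fully Nonlinear Operators}
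\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we show that the free boundary theory of the obstacle problem
$F(D^2u)=\chi_{\{u>0\}}$, $u\ge0$, which is known for convex operators, is false for concave operators in every dimension $n\ge4$. We construct a smooth, concave, uniformly elliptic $F$ and a homogeneous $C^{1,1}$ solution in $\R^2\times\R^2$ whose coincidence set is $\{|x|\le|y|\}$. This set has density $1/2$ at every free boundary point, and yet the free boundary is the cone over the Clifford torus. Consequently, the upper free boundary in the double obstacle problem for a smooth convex operator can have conical singularities. We also prove that four is the lowest dimension in which a homogeneous counterexample exists.
\end{abstract}

\maketitle

\section{Introduction}

The basic result on the obstacle problem
\begin{equation}\label{OP}\tag{$OP$}
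F(D^2u)=\chi_{\{u>0\}},\qquad u\ge0,
\end{equation}
is the dichotomy of Caffarelli \cite{Caf77,Caf98}: at a free boundary point, either the coincidence set $\{u=0\}$ has density zero, or the free boundary is a $C^1$ hypersurface nearby. It was proved for the Laplacian, and it was extended to convex uniformly elliptic $F$ in \cite{Lee98}. For convex $F$, problems without the sign condition were treated in \cite{LS01,FS14,IM16} and the singular set in \cite{SY}. The starting point of the theory is that global solutions of \eqref{OP} are convex. This is where the convexity of $F$ enters: it makes the pure second derivatives of $u$ supersolutions of the linearized equation.

Concave operators have the same interior regularity theory as convex ones, and they arise as soon as a convex equation is constrained from above. For them, however, pure second derivatives are subsolutions, and the dichotomy has remained open. In their work on the double obstacle problem, Lee and Park \cite[Remark 3.3]{LP} name this gap as the reason why they reach only one of the two free boundaries, whereas both were reached for the Laplacian in \cite{LPS}. For concave $F$ in the plane, global solutions are convex, and those with a thick coincidence set are half-space solutions, see \cite{LS01} and \cite[Proposition 2.2]{CL}. In higher dimensions the known results are conditional. The classification of global solutions for concave $F$ in \cite[Theorem 1.5]{CL} takes their convexity as a hypothesis, \cite{LP18} replaces the convexity of $F$ by another structural condition, and \cite{Zah} proves smoothness of the free boundary for general smooth $F$ under a flatness assumption.

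In this paper, we prove that the dichotomy fails for concave operators when $n\ge4$. There are a smooth, concave, uniformly elliptic $F$ and a solution of \eqref{OP} in $\R^4=\R^2\times\R^2$ which agrees near its free boundary with
\begin{equation}\label{profile}
\frac{\big((|x|^2-|y|^2)^+\big)^2}{|x|^2}.
\end{equation}
Thus global solutions need not be convex, and uniform thickness of the coincidence set does not give regularity of the free boundary. By the Evans--Krylov theorem, every solution of $F(D^2u)=1$ is smooth. The singularity is therefore produced by the obstacle, and not by a singular solution of the equation as in \cite{NV}, or by a degeneracy of the operator as for the corners in the $p$-obstacle problem \cite{FKR}.

\subsection{Methodology and contents}

We first build the function and then find an operator which is constant on its Hessians. This order of steps is that of Nadirashvili and Vl\u{a}du\c{t} \cite{NV}. For a general elliptic operator it is enough that differences of Hessians be uniformly indefinite. For a concave operator much more is required: each Hessian must minimize $M\mapsto\tr(AM)$ among all the Hessians, for some positive definite $A$. The Evans--Krylov theorem rules this out for non-polynomial homogeneous functions of degree two on the whole space. We show that it can be achieved on the cone $\{|y|\le|x|\}$.

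Regard $x$ and $y$ as complex numbers. Up to a quadratic polynomial, \eqref{profile} is the plurisubharmonic function $|y^2/x|^2$. It has the minimizing property off the plane $\{y=0\}$, but the matrices $A$ degenerate at this plane. The main idea is to add a large multiple of $\re(y^3/x)$. This term is pluriharmonic, so it leaves the Levi form unchanged, and it is of lower order far from the plane. On the other hand, $\partial_y(y^3/x)=3y^2/x$. Hence, near the plane and to leading order, the Levi form of the sum is a \emph{convex} quadratic function of its remaining second derivatives. This relation is a concave equation which does not degenerate.

The main difficulty is that the relation holds only to leading order, and the term which corrects it is too large to be cut off. We cancel this term by a corrector which oscillates along the circles $\{(e^{it}x,e^{it}y)\}$ and solves a concave equation of its own. The implicit function theorem then gives an exact solution.

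We note that the cone $\{|x|=|y|\}$ also occurs in \cite{Fer}, as the switching set of a solution of degree larger than two to a Bellman equation without obstacle. The construction there is different and is not used here.

In Section \ref{sec-op}, we pass from local conditions on a set of matrices to a smooth concave operator. In Section \ref{sec-ex}, we construct the solution: the region away from $\{y=0\}$ is treated in Subsection \ref{sub-out}, the corrector in Subsection \ref{sub-cor}, and the region near $\{y=0\}$ in Subsection \ref{sub-in}. In Section \ref{sec-3d}, we classify homogeneous solutions in dimension three.

\subsection{Relation with the double obstacle problem}\label{sub-do}

The double obstacle problem for a convex operator $\tilde F$ in a domain $D$ reads
\begin{equation}\label{FB}\tag{$FB$}
\left\{\begin{array}{ll}
\tilde F(D^2w)\ge0&\quad\text{in }\{w>\phi_1\}\cap D,\\
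\tilde F(D^2w)\le0&\quad\text{in }\{w<\phi_2\}\cap D,\\
\phi_1\le w\le\phi_2&\quad\text{in }D.
\end{array}\right.
\end{equation}
Where $w>\phi_1$, the function $\phi_2-w$ solves an obstacle problem for a concave operator. Conversely, let $u$ be a bounded solution of \eqref{OP} in $D$ with $F$ concave, and choose $c>0$ with $F(cI)=1$. Put
\begin{equation}\label{flip}
\tilde F(M)=1-F(cI-M),\qquad \phi_2(X)=\tfrac c2|X|^2,\qquad w=\phi_2-u.
\end{equation}
Then $\tilde F$ is convex, $\tilde F(0)=0$, and $\tilde F(D^2w)=\chi_{\{w=\phi_2\}}$. Hence $w$ solves \eqref{FB} for any constant $\phi_1<\inf w$.

\subsection{Notations}
The following symbols are used in all sections.
$$\begin{array}{ll}
C,\ c&\text{positive constants, which may change from line to line}\\
\Sym^n,\ \Her&\text{real symmetric $n\times n$ matrices, Hermitian $2\times2$ matrices}\\
|M|&\text{the Euclidean norm of a matrix}\\
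a\cdot b,\ ab^T,\ ab^*&\textstyle\sum a_ib_i,\ (a_ib_j),\ (a_i\bar b_j),\text{ for }a,b\in\C^2\\
\Omega(u),\ \Lambda(u),\ \Gamma(u)&\{u>0\},\ \{u=0\},\ \partial\{u>0\}\\
\chi_E&\text{the indicator function of }E\\
\psi&\text{a fixed smooth radial function on $\C$, $0\le\psi\le1$,}\\
&\text{with $\psi=1$ for $|z|\le1$ and $\psi=0$ for $|z|\ge2$}
\end{array}$$
A linear functional on $\Sym^n$ or on $\Her$ is called \emph{positive} if it is strictly positive on every nonzero positive semidefinite matrix. Derivatives such as $DF(M)$ are regarded as linear functionals.

\subsection{Conditions on $F$}
We consider operators $F:\Sym^n\to\R$ with the following properties.
\begin{enumerate}[(F1)]
\item $F(0)=0$.
\item There are $0<\lambda_0\le\lambda_1$ with $\lambda_0|N|\le F(M+N)-F(M)\le\lambda_1|N|$ for all $M$ and all $N\ge0$.
\item $F$ is concave.
\item $F\in C^\infty(\Sym^n)$.
\end{enumerate}

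\subsection{Definitions}
A \emph{solution} of \eqref{OP} is a nonnegative $C^{1,1}_{loc}$ function which satisfies the equation almost everywhere. It is \emph{global} if it is defined on $\R^n$, and \emph{homogeneous} if moreover $u(rX)=r^2u(X)$ for $r>0$. A homogeneous solution is its own blowup at the origin. A \emph{half-space solution} is one of the form $c((X\cdot e)^+)^2$, with $c>0$ and $|e|=1$.

\begin{definition}[Thickness]
The thickness of $\Lambda(u)$ in $B_r(X)$, denoted by $\delta_r(u,X)$, is $r^{-1}$ times the width of the narrowest slab which contains $\Lambda(u)\cap B_r(X)$.
\end{definition}

\begin{definition}[Local equation]\label{def-loc}
Let $\K\subset\Sym^n$ be compact and let $M\in\K$. A \emph{local equation for $\K$ at $M$} is a smooth function $\Phi$, defined near $M$, such that
\begin{enumerate}[(i)]
\item $\Phi=0$ on $\K$ near $M$;
\item $D\Phi(M)$ is positive and $D^2\Phi(M)$ is negative definite;
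\item $D\Phi(M)(M'-M)>0$ for every $M'\in\K\setminus\{M\}$.
\end{enumerate}
\end{definition}

\subsection{Main Theorems}

\begin{theorem}[A singular global solution]\label{thm-1}
There are an operator $F$ on $\Sym^4$ satisfying (F1)--(F4) and a homogeneous solution $u\in C^{1,1}(\R^4)$ of \eqref{OP} such that
$$\Lambda(u)=\{(x,y)\in\R^2\times\R^2:\ |x|\le|y|\}.$$
The function $u$ is smooth in $\overline{\Omega(u)}\setminus\{0\}$, and it equals \eqref{profile} where $|y|\ge|x|/2>0$. The same function solves \eqref{OP} for a Bellman operator $M\mapsto\min_{A\in\mathfrak A}\tr(AM)$, where $\mathfrak A$ is a compact set of positive definite matrices.
\end{theorem}

\begin{cor}\label{cor-1}
Let $n\ge4$.
\begin{enumerate}[(i)]
\item There are $F$ satisfying (F1)--(F4) and a non-convex global solution $u$ of \eqref{OP} in $\R^n$ with the following properties. At every $X\in\Gamma(u)$, the set $\Lambda(u)$ has density $1/2$ and $\delta_r(u,X)\ge1/2$ for all $r>0$. At the points of an $(n-4)$-dimensional subspace, $\Gamma(u)$ has no tangent plane, and the blowup of $u$ is neither a polynomial nor a half-space solution.
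\item There is a solution $w$ of \eqref{FB} in $B_1$, with a smooth, convex, uniformly elliptic $\tilde F$ and polynomial obstacles satisfying $\phi_1<\phi_2$ and $\tilde F(D^2\phi_2)=1$, whose upper free boundary is the singular cone $\Gamma(u)\cap B_1$ of (i).
\end{enumerate}
\end{cor}

The dimension in Theorem \ref{thm-1} cannot be lowered.

\begin{theorem}[Homogeneous solutions in low dimensions]\label{thm-2}
Let $n\le3$ and let $F$ satisfy (F1)--(F4). Then every nonzero homogeneous solution of \eqref{OP} is a quadratic polynomial or a half-space solution.
\end{theorem}

\begin{remark}
Blowups of solutions of \eqref{OP} are not known to be homogeneous, so Theorem \ref{thm-2} does not decide the dichotomy for $n=3$. This is the only dimension which we leave open. We also make no claim about operators that depend only on the eigenvalues of $D^2u$, and we do not estimate the ratio $\lambda_1/\lambda_0$ in Theorem \ref{thm-1}. Finally, Corollary \ref{cor-1}(ii) concerns separated obstacles. It shows that the general concave theory discussed in \cite{LP} cannot hold for $n\ge4$, but it is not a counterexample at the special points studied there, where the two obstacles meet and the blowup is a half-space solution.
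\end{remark}

\section{Construction of Concave Operators}\label{sec-op}

In this section, we reduce the search for $F$ to a problem at one matrix at a time. The two statements below are variants of Ghomi's construction of convex hypersurfaces through a given submanifold \cite{Gho}. Since we need ellipticity, and since our set $\K$ need not be a manifold, we give the proofs.

\subsection{Gluing of local equations}

\begin{prop}\label{glue}
Let $\K\subset\Sym^n$ be compact, and suppose that $\K$ has a local equation $\Phi_M$ at each $M\in\K$. Then there is $F_0$ satisfying (F2)--(F4) with $F_0=0$ on $\K$. If, for some fixed $M_0\in\Sym^n$, we have $D\Phi_M(M)(M+M_0)>0$ for all $M\in\K$, then we can also arrange that $DF_0(M)(M+M_0)>0$ on $\K$.
\end{prop}

\begin{proof}
First, a local equation $\Phi$ at $M$ is also one at all nearby points $M_1\in\K$. Indeed, take an open ball $U$ about $M$ in which $D^2\Phi<0$ and $\Phi=0$ on $\K$. Condition (iii) at $M_1$ follows from strict concavity if $M'\in\K\cap U$, and from compactness if $M'\in\K\setminus U$. The inequality involving $M_0$ persists as well.

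Thus we can cover $\K$ by finitely many open sets $U_j$, with functions $\Phi_j\in C^\infty(U_j)$ which are local equations at all points of $\K\cap U_j$. Take $\theta_j\in C_c^\infty(U_j)$ with $\sum\theta_j^2>0$ on $\K$, and set
$$\Phi=\sum_j\theta_j^2\,(\Phi_j-k\Phi_j^2),\qquad k>0.$$
On $\K$ we have $\Phi=0$ and $D\Phi=\sum\theta_j^2D\Phi_j$. Moreover, for a unit direction $N\in\Sym^n$,
$$\partial_{NN}\Phi=\sum_j\Big(\theta_j^2\partial_{NN}\Phi_j+4\theta_j\,\partial_N\theta_j\,\partial_N\Phi_j-2k\theta_j^2(\partial_N\Phi_j)^2\Big)\le-c+\frac2k\sum_j(\partial_N\theta_j)^2$$
on $\K$, with $c$ independent of $k$. For large $k$, therefore, $\Phi$ is a local equation at every point of $\K$, and it inherits the inequality involving $M_0$.

Next, choose $\delta>0$ such that $D\Phi$ is positive and $D^2\Phi<0$ in the closed $2\delta$-neighborhood of $\K$. If $\mathcal N$ is a sufficiently small compact neighborhood of $\K$, then
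$$\Phi(M')\le\Phi(M)+D\Phi(M)(M'-M)\quad\text{for all }M,M'\in\mathcal N.$$
For $|M-M'|\le\delta$ this is concavity, and for $|M-M'|\ge\delta$ it follows from (iii) by compactness. Hence
$$\Psi(M')=\min_{M\in\mathcal N}\big(\Phi(M)+D\Phi(M)(M'-M)\big)$$
is concave and uniformly elliptic on $\Sym^n$, and it equals $\Phi$ on $\mathcal N$.

Finally, let $\Psi_s$ be the mollification of $\Psi$ at scale $s$. Take a smooth $\theta$, compactly supported in the interior of $\mathcal N$ and equal to $1$ near $\K$, and put $F_0=\theta\Psi+(1-\theta)\Psi_s$. This function is smooth and equals $\Phi$ near $\K$. Off the support of $\theta$ it equals $\Psi_s$, and on this support it tends to $\Phi$ in $C^2$ as $s\to0$. So it satisfies (F2) and (F3) for small $s$.
\end{proof}

\subsection{Local equations at immersed points}

\begin{lemma}\label{imm}
Let $H$ be a smooth map from a manifold to $\Sym^n$, let $K$ be a compact subset of the manifold, and suppose that $H$ is an immersion at $p\in K$. Let $\A$ be a positive functional such that $\A\circ H$ has a strict global minimum at $p$, with positive definite Hessian. Then $\K=H(K)$ has a local equation $\Phi$ at $H(p)$ with $D\Phi(H(p))=\A$.
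\end{lemma}

\begin{proof}
Translate so that $H(p)=0$. Since the minimum is strict, the points of $\K$ near $0$ are images of points near $p$. Write $M=M^\top+M^\perp$ according to the image of $dH(p)$ and its orthogonal complement. The image of a neighborhood of $p$ is a graph $M^\perp=\Gamma(M^\top)$, with $\Gamma(0)=0$ and $D\Gamma(0)=0$. By hypothesis, $\A$ vanishes on the image of $dH(p)$, and $D^2(\A\circ\Gamma)(0)>0$. Hence
$$\Phi(M)=\A\big(M^\perp-\Gamma(M^\top)\big)-\big|M^\perp-\Gamma(M^\top)\big|^2$$
has the required properties.
\end{proof}

\section{Existence of a Singular Global Solution}\label{sec-ex}

In this section, we construct a function on $\{x\ne0\}$ whose set of Hessians admits local equations, and we deduce Theorem \ref{thm-1}.

\subsection{The model functions}\label{sub-mod}

We identify $\R^4$ with $\C^2$. On $\{x\neq0\}$ we put
$$z=y/x,\qquad \omega=x/\bar x=e^{i\vartheta}.$$
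The map $(z,\omega)$ identifies the set of real lines through the origin in $\{x\ne0\}$ with $\T=\C\times\mathbb S^1$. We write $\T_R=\{(z,\omega):|z|\le R\}$. Until the last step of the construction, all our functions have the form $v=|x|^2V(z,\omega)$. By a $C^k$ or $C^{k,\alpha}$ norm of $v$ on a subset of $\T$ we mean that of $V$. The Hessian $D^2v$, taken in $\R^4$, is a map from $\T$ to $\Sym^4$, and the chain rule gives
\begin{equation}\label{chain}
|D^2v|\le C\sum_{j+k\le2}(1+|z|)^j\,|\nabla_z^j\partial_\vartheta^kV|.
\end{equation}
If $\A_p$, $p\in\T$, is a smooth family of positive functionals, then $V\mapsto\A_p(D^2v)$ is an elliptic operator on $\T$, because $(z,\omega)$ is a submersion.

A matrix $M=D^2v$ is determined by the complex matrices $\sL(M)=(v_{i\bar j})$ and $\sB(M)=(v_{ij})$, where the indices refer to $\partial_x,\partial_y$ and their conjugates. We denote by $\sbb(M)\in\C^2$ the second column of $\sB(M)$, and we write $\sL v,\sB v,\sbb v$ for the values at $D^2v$. For $\xi,\eta\in\C^2$ we set
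$$\sL[\xi,\eta]=\sum v_{i\bar j}\xi_i\bar\eta_j,\qquad\sB[\xi,\eta]=\sum v_{ij}\xi_i\eta_j,$$
and we use the first notation for any Hermitian matrix. The real quadratic form of $M$ is $2\sL[\xi,\xi]+2\re\sB[\xi,\xi]$, and $\tr M=4\tr\sL$. If $M\ge0$, then $|\sB[\xi,\xi]|\le\sL[\xi,\xi]$, and by polarization
\begin{equation}\label{CS}
|\sL[\xi,\eta]|,\ |\sB[\xi,\eta]|\le\big(\sL[\xi,\xi]\,\sL[\eta,\eta]\big)^{1/2}.
\end{equation}

With $g=y^2/x$, our building blocks are
$$h_0=\tfrac23\re\frac{y^3}{x},\qquad h_1=|g|^2,\qquad h_*=2\re(g^2\bar z),\qquad q_s=s^4|x|^2-2s^2|y|^2.$$
Note that $h_1+q_s=|x|^2(s^2-|z|^2)^2$. Let
$$m=(-z^2,2z),\qquad \ell=(-z,1).$$
The holomorphic derivatives of $g$ and $z$ are $\partial g=m$, $\partial^2g=2\ell\ell^T/x$ and $\partial z=\ell/x$. It follows that
\begin{equation}\label{model}
\sL h_1=mm^*,\quad \sB h_1=2\bar\omega\bar z^2\,\ell\ell^T,\quad \sL h_0=0,\quad
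\sB h_0=\begin{pmatrix}\frac23z^3&-z^2\\-z^2&2z\end{pmatrix}.
\end{equation}
The mixed derivatives of $g^2\bar z$ form the matrix $2\omega z^2m\ell^*$. Thus we have the identities
\begin{equation}\label{key}
\sbb h_0=m,\qquad \sbb h_1=2\bar\omega\bar z^2\ell,\qquad \sL h_*=m(\sbb h_1)^*+(\sbb h_1)m^*.
\end{equation}

\subsection{Supporting functionals away from $\{y=0\}$}\label{sub-out}

A diagonal complex linear map sends any point with $xy\ne0$ to $(1,1)$. In this subsection, we work at that point, with a pluriharmonic term of arbitrary size.

\begin{lemma}\label{out}
There is an absolute constant $c_0>0$ with the following property. Let $\kappa\in\C$, $\tau=(1+|\kappa|)^{-1}$, and
$$h=h_1+\tfrac23\re\big(\kappa y^3/x\big)+f,$$
where $f$ is smooth and
\begin{equation}\label{small}
|D^2f|\le c_0(1+|z|^4)\ \text{ on }\T,\qquad \|f\|_{C^4(\{|z-1|\le1/2\})}\le c_0\tau.
\end{equation}
Then $D^2h$ is an immersion at $p=(1,1)\in\T$, and there is a positive functional $\A$ such that
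\begin{equation}\label{supp}
\A(D^2h)-\A(D^2h(p))\ge c\,d\ \text{ on }\T,\qquad d:=|z-1|^2(1+|z|^2)+\tau|\omega-1|^2.
\end{equation}
Moreover, $\A(D^2h(p)+D^2q_s)>0$ for all $s\ge1$.
\end{lemma}

\begin{proof}
All constants in this proof are independent of $\kappa$. Write $\kappa=|\kappa|e^{i\alpha}$, and let $\xi=(2,1)$, $\eta=(1,1)$. For $\nu\in\C$, $\sigma\in\R$ and $\mu>0$, we define
\begin{align*}
\mathcal J_{\nu,\sigma}&=\sL[\eta,\eta]+\re\big(\nu\sL[\xi,\eta]\big)-\tau\re\Big((1+i\sigma)\sB[\xi,\xi]+8e^{-i\alpha}\sB[\xi,\eta]\Big),\\
\A_{\nu,\sigma}&=\sL[\xi,\xi]+\mu\,\mathcal J_{\nu,\sigma}.
\end{align*}
If $(\nu,\sigma)$ stays in a bounded set and $\mu$ is small, then \eqref{CS} gives $\A_{\nu,\sigma}\ge\frac12(\sL[\xi,\xi]+\mu\sL[\eta,\eta])$ on positive semidefinite matrices. So $\A_{\nu,\sigma}$ is positive.

\emph{Step 1: $f=0$.} By \eqref{model}, the values at $D^2h$ are
\begin{gather*}
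\sL[\xi,\xi]=4|z|^2|1-z|^2,\qquad \sL[\eta,\eta]=|z|^2|2-z|^2,\qquad \sL[\xi,\eta]=2|z|^2(1-z)(2-\bar z),\\
\sB[\xi,\xi]=\kappa\big(\tfrac83z^3-4z^2+2z\big)+2\bar\omega\bar z^2(1-2z)^2,\\
\sB[\xi,\eta]=\kappa\big(\tfrac43z^3-3z^2+2z\big)+2\bar\omega\bar z^2(1-2z)(1-z).
\end{gather*}
The differential of $\sL[\xi,\eta]$ at $z=1$ is $-2\,dz$, and $\tau|\kappa|\le1$. Hence there is $\nu_0$, with $|\nu_0|\le C$, such that $J:=\mathcal J_{\nu_0,0}(D^2h)$ satisfies $\nabla_zJ(p)=0$. We have $J=J_1(z)+\tau\re(\bar\omega J_2(z))$, where $J_1,J_2$ are polynomials in $z,\bar z$ of degree at most four with bounded coefficients. Furthermore,
\begin{gather*}
J(0,\omega)=0,\qquad J(1,\omega)-J(p)=\tau|\omega-1|^2,\\
J(p)=1-\tau\big(2+\tfrac23\re\kappa+\tfrac83|\kappa|\big)\le-1.
\end{gather*}
Therefore, with an absolute constant $r_0\in(0,1/2)$,
$$J-J(p)\ge\left\{\begin{array}{ll}
1/2&\quad\text{if }|z|\le r_0,\\[2pt]
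\frac\tau2|\omega-1|^2-C|z-1|^2&\quad\text{if }|z-1|\le1/2,\\[2pt]
-C(1+|z|^4)&\quad\text{otherwise.}
\end{array}\right.$$
In the second line we used $|\nabla_zJ(1,\omega)|\le C\tau|\omega-1|$. Since $\A_{\nu_0,0}(D^2h)=4|z|^2|1-z|^2+\mu J$, we obtain \eqref{supp} for $\A_{\nu_0,0}$, if $\mu$ is a small absolute constant.

We fix $\mu$ so small that, in addition, $\mu|J(p)|\le1/4$ and, whenever $|\nu-\nu_0|+|\sigma|\le1$, the functional $\A_{\nu,\sigma}$ is positive and
\begin{equation}\label{qs}
\A_{\nu,\sigma}(D^2q_s)=4s^4-2s^2+O(\mu s^4)\ge1\quad\text{for }s\ge1.
\end{equation}

\emph{Step 2: general $f$.} Consider the affine map of $\R^3$ given by
$$(\nu,\sigma)\longmapsto\big(\nabla_z,\ \tau^{-1}\partial_\vartheta\big)\,\A_{\nu,\sigma}(D^2h)\,\big|_p .$$
For $f=0$ it vanishes at $(\nu_0,0)$. Its linear part is then bounded and block triangular, with diagonal blocks $\nu\mapsto-2\mu\nabla_z\re(\nu z)$ and $\sigma\mapsto-2\mu\sigma$, so it has a bounded inverse. By \eqref{small}, the term $f$ changes the coefficients of the affine map by at most $Cc_0$. For small $c_0$, the map thus remains invertible, and it vanishes at a point with $|\nu-\nu_0|+|\sigma|\le Cc_0$. We take $\A=\A_{\nu,\sigma}$. The invertibility says that three linear functions of $D^2h$ have independent differentials at $p$, so $D^2h$ is an immersion there.

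The function $W=\A(D^2h)-\A_{\nu_0,0}(D^2(h-f))$ has a critical point at $p$. On $\{|z-1|\le1/2\}$, its second derivatives in $z$ are bounded by $Cc_0$, and those involving $\vartheta$ are bounded by $Cc_0\tau$. On all of $\T$ we have $|W|\le Cc_0(1+|z|^4)$. Hence $|W-W(p)|\le Cc_0\,d$ on $\T$, and \eqref{supp} follows from Step 1 for small $c_0$. The last assertion follows from \eqref{qs} and $\A(D^2h(p))\ge-1/4-Cc_0$.
\end{proof}

\subsection{The corrector}\label{sub-cor}

Near $\{y=0\}$ we will have to add a multiple of $h_*$ to the model. The function $h_*/|g|^2$ grows like $|z|$, and Lemma \ref{out} will only allow us to cut off terms of slower growth. The next proposition provides a function which cancels $h_*$ at infinity, and which solves a concave equation with coefficients depending on $z$.

For $z\neq0$ we use the variables
$$t=\log|z|,\qquad e^{i\theta}=g/\bar g=\omega z^4/|z|^4.$$
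For fixed $z$, the angle $\theta$ is a coordinate on the circle $\{z\}\times\mathbb S^1$.

\begin{prop}\label{corr}
There are a smooth function $v=|x|^2V(z,\omega)$ on $\{x\neq0\}$ and a smooth function $G(z,E)$ on $\C\times\Her$, concave in $E$, such that
\begin{enumerate}[(i)]
\item $G(z,\sL v)=0$ and $D_EG(z,\sL v)$ is positive, at every point of $\T$;
\item for large $t$ we have $v+h_*=|g|^2U(t,\theta)$, where $U$ and each of its derivatives are $O(e^{t/2})$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: a linear operator.} Let $\xi_z=(2,z)$, $\eta_z=(1,z)$ and $\gamma=10^{-3}$. The functionals
$$S_z(E)=\psi(4z)\tr E+\big(1-\psi(4z)\big)\big(E[\xi_z,\xi_z]+\gamma E[\eta_z,\eta_z]\big)$$
are positive on $\Her$. The elliptic operator $\mathcal Pv=S_z(\sL v)$ commutes with separate rotations of $x$ and $y$, and with $(x,y)\mapsto(\bar x,\bar y)$. Since $m\cdot\xi_z=0$ and $\ell\cdot\eta_z=0$, \eqref{key} gives
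\begin{equation}\label{Ph}
\mathcal Ph_*=0\quad\text{for }t\ge0.
\end{equation}
In the local holomorphic coordinates $(\log g,\log z)$, the coordinate vector fields are $x\eta_z$ and $-x\xi_z$. Hence, for a function $|g|^2U(t,\theta)$,
\begin{equation}\label{frame}
\begin{gathered}
\sL[\eta_z,\eta_z]=|z|^4(U+U_{\theta\theta}),\qquad \sL[\xi_z,\xi_z]=\tfrac14|z|^4U_{tt},\\
\sL[\eta_z,\xi_z]=-\tfrac12|z|^4(U_t-iU_{t\theta}).
\end{gathered}
\end{equation}
In particular, for $t\ge0$,
$$\mathcal P\big(|g|^2f(t)e^{ij\theta}\big)=\tfrac14|z|^4\big(f''-4\gamma(j^2-1)f\big)e^{ij\theta}.$$
For $|j|\le6$ we have $4\gamma(j^2-1)<1/4$. So all solutions of
\begin{equation}\label{ode}
f''=4\gamma(j^2-1)f,\qquad |j|\le6,
\end{equation}
are $O(e^{t/2})$ as $t\to\infty$, together with their derivatives.

\emph{Step 2: a solution whose Levi form embeds the circles.} For $j=2,3$, the function
$$y^{4j}x^{1-3j}\bar x^{1-j}\sum_{k\ge0}a_k|z|^{2k},\qquad a_0=1,\quad a_{k+1}=-\frac{(k+3j-1)(k+j-1)}{(k+1)(k+4j+1)}\,a_k,$$
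is smooth and harmonic for $|z|<1$. It has the form $|g|^2f_j(t)e^{ij\theta}$ with $f_j$ real, and $\mathcal P$ annihilates it for $|z|<1/4$. By the symmetries and the ellipticity of $\mathcal P$, the equation $\mathcal P(|g|^2f_je^{ij\theta})=0$ is a nonsingular linear ordinary differential equation on $\R$ with real coefficients. We continue $f_j$ from $\{|z|<1/4\}$ as a solution of this equation, and we put
$$v_0=|g|^2\big(f_2(t)\cos2\theta+f_3(t)\cos\varphi\big),\qquad\varphi=3\theta+\pi/4.$$
Then $v_0$ is smooth on $\{x\ne0\}$ and $\mathcal Pv_0=0$.

By \eqref{ode}, $\beta_j=f_j'/f_j$ tends to one of the numbers $\pm2\sqrt{\gamma(j^2-1)}$ as $t\to\infty$. We fix a compact interval $I\subset(0,\infty)$ on which $f_j\ne0$, $\beta_j\neq0$ and $8\beta_2\ne3\beta_3$. We claim that
\begin{equation}\label{emb}
(z,\omega)\mapsto(z,\sL v_0)\ \text{ is an embedding of }\{t\in I\}\subset\T\text{ into }\C\times\Her.
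\end{equation}
Fix $z$. By \eqref{frame} and $8\beta_2\neq3\beta_3$, the three quantities
$$\cos2\theta,\qquad\cos\varphi,\qquad 2f_2'\sin2\theta+3f_3'\sin\varphi$$
are linear functions of $\sL v_0$. Since $\sin2\theta$ and $\sin\varphi$ have no common zero, they define an immersion of the circle. Suppose that they agree at $\theta$ and $\theta'$. Then $2\theta'\equiv\pm2\theta$ and $\varphi'\equiv\pm\varphi$ modulo $2\pi$. The two signs cannot both be negative, because $\theta+\theta'\in\pi\mathbb Z$ is incompatible with $3(\theta+\theta')\equiv-\pi/2$. So one congruence holds with the positive sign, and the third quantity shows that the other does too. Hence $\theta'\equiv\theta$, which proves \eqref{emb}.

\emph{Step 3: a concave perturbation.} For $z\neq0$, the quadratic form
$$Q_z(E)=|E[\eta_z,\eta_z]|^2+|E[\eta_z,\xi_z]|^2+|E[\xi_z,\xi_z]|^2$$
is positive definite on $\Her$. By \eqref{frame}, $Q_z(\sL v_0)$ is a trigonometric polynomial in $\theta$ of degree at most six, whose coefficients depend only on $t$. Take a smooth $k(t)\ge0$, supported in the interior of $I$ and positive on a closed interval $I'$ with nonempty interior. Solving one ordinary differential equation for each Fourier mode, we find $v_1=|g|^2U_1(t,\theta)$, vanishing to the left of $I$, with
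$$\mathcal Pv_1=k(t)\,Q_z(\sL v_0).$$
To the right of $I$, the Fourier coefficients of $U_1$ solve \eqref{ode}.

Let $\zeta(t)$ be smooth, equal to $0$ to the left of $I'$ and to $1$ to its right. By \eqref{Ph}, $\mathcal P(\zeta h_*)$ is supported in $\{t\in I'\}$, so $\mathcal P(\zeta h_*)/k$, extended by zero, is smooth. For small $a$ we put
$$v^a=v_0+av_1-a^2\zeta h_*.$$
Then $\mathcal Pv^a=0$ for $t\notin I$, and for $t\in I$
$$\mathcal Pv^a=ak\big(Q_z(\sL v^a)+a\,e\big),\qquad e=\frac{Q_z(\sL v_0)-Q_z(\sL v^a)}{a}-\frac{\mathcal P(\zeta h_*)}{k}.$$
The function $e$ is smooth in $(a,z,\omega)$, including at $a=0$. By \eqref{emb}, the map $(a,z,\omega)\mapsto(a,z,\sL v^a)$ is an embedding for $|a|\le a_*$ and $t\in I$, if $a_*$ is small. Hence $e=\tilde e(a,z,\sL v^a)$ there, for some $\tilde e\in C_c^\infty(\R\times\C\times\Her)$. We define
$$G^a(z,E)=S_z(E)-a\,k(\log|z|)\big(Q_z(E)+a\,\tilde e(a,z,E)\big).$$
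Then $G^a(z,\sL v^a)=0$ on $\T$. Fix $a>0$ so small that $Q_z+a\tilde e$ is convex in $E$ for $t\in I$, and that $D_EG^a(z,\sL v^a)$ is positive. The functions $v=a^{-2}v^a$ and $G(z,E)=G^a(z,a^2E)$ satisfy (i), and $G$ is concave in $E$. To the right of $I$ we have $v+h_*=a^{-2}(v_0+av_1)$, so (ii) follows from \eqref{ode}.
\end{proof}

\subsection{An exact equation near $\{y=0\}$}\label{sub-in}

From now on $v$ and $G$ are fixed. In this subsection, we remove the dependence of $G$ on $z$, by reading $z$ from the Hessian of the large term $\e^{-1}h_0$. For $\e>0$ and $M\in\Sym^4$, we put
$$P(M)=\e\,\sbb(M),\qquad Z(M)=\tfrac12P_2(M),\qquad E(M)=\frac{\sL(M)-P(M)P(M)^*}{\e},$$
where $P_2$ is the second component of $P$, and
\begin{equation}\label{Phi}
\Phi_\e(M)=G\big(Z(M),E(M)\big)-\sqrt\e\,|E(M)|^2-\e^3|M|^2.
\end{equation}
Let $R\ge1$. The constants in this subsection may depend on $R$, but not on $\e$.

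\begin{lemma}\label{ift}
For small $\e>0$ there is a function $w_\e$ on $\T_{5R}$, smooth in the interior, such that $\|w_\e\|_{C^4(\T_{5R})}\to0$ as $\e\to0$ and
$$\Phi_\e\Big(D^2\big(\e^{-1}h_0+h_1+\e(h_*+v+w_\e)\big)\Big)=0\quad\text{on }\T_{5R}.$$
\end{lemma}

\begin{proof}
Let $M=D^2(\e^{-1}h_0+h_1+\e(h_*+v+w))$. By \eqref{model} and \eqref{key},
$$P(M)=m+\e\,\sbb h_1+\e^2\,\sbb(h_*+v+w),\qquad \sL(M)=mm^*+\e\,\sL(h_*+v+w).$$
The last identity in \eqref{key} cancels the term of order $\e$ in $PP^*$. Therefore
\begin{equation}\label{expand}
P(M)=m+O(\e),\qquad Z(M)=z+O(\e),\qquad E(M)=\sL(v+w)+O(\e),
\end{equation}
where the remainders are polynomials in $\e$ and $D^2w$ with smooth coefficients. So is $\e M$. Thus $\Phi_\e(M)$ is a smooth function of $(\sqrt\e,z,\omega,D^2w)$, also at $\e=0$, where it equals $G(z,\sL(v+w))$. It defines a $C^1$ map of $(\sqrt\e,w)\in\R\times C^{4,1/2}(\T_{5R})$ into $C^{2,1/2}(\T_{5R})$, which vanishes at $(0,0)$. Its derivative in $w$ at this point is the elliptic operator
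$$\mathcal Lw=D_EG(z,\sL v)(\sL w).$$

We impose no boundary condition, and we claim that $\mathcal L$ has a bounded right inverse. On functions vanishing on $\partial\T_{5R}$, the operator is Fredholm. Its range is the annihilator of the finite dimensional space of smooth solutions of $\mathcal L^*\phi=0$ which vanish on the boundary. If such a $\phi$ annihilates $\mathcal Lw$ for all smooth $w$, then Green's formula shows that its normal derivative vanishes too, and $\phi\equiv0$ by unique continuation \cite{Aro}. Hence $\mathcal L$ becomes surjective, with finite dimensional kernel, after finitely many smooth functions are added to the Dirichlet space. This proves the claim.

The implicit function theorem now gives $w_\e\to0$ in $C^{4,1/2}$. The equation for $w_\e$ is smooth and elliptic for small $\e$, so $w_\e$ is smooth in the interior.
\end{proof}

We define, on all of $\{x\neq0\}$,
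\begin{equation}\label{ue}
u_\e=h_1+\e^{-1}\psi(\e^2z)\,h_0+\e\,\psi\Big(\frac z{2R}\Big)(h_*+v+w_\e).
\end{equation}
For small $\e$, this function is smooth and $\Phi_\e(D^2u_\e)=0$ on $\T_{2R}$.

\begin{lemma}\label{in}
Let $\e$ be small, depending on $R$, and let $\rho\ge2R$. Then $\Phi_\e$ is a local equation for $D^2u_\e(\T_\rho)$ at every $M\in D^2u_\e(\T_R)$.
\end{lemma}

\begin{proof}
Let $M=D^2u_\e(z,\omega)$ with $|z|\le R$, and write $P,Z,E$ for the values at $M$. They are bounded by \eqref{expand}, and $|M|\le C/\e$. For another matrix $M'$, we denote the increments from $M$ to $M'$ by $\delta M,\delta\sL,\delta P,\delta Z,\delta E$. The functional
$$S=D_EG(Z,E)-2\sqrt\e\,\langle E,\cdot\rangle$$
is bounded. By \eqref{expand} and Proposition \ref{corr}(i), it satisfies $S(N)\ge c\tr N$ for $N\ge0$, if $\e$ is small. Differentiating \eqref{Phi}, we get
\begin{equation}\label{dPhi}
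\e\,D\Phi_\e(M)(\delta M)=S\big(\delta\sL-\delta P\,P^*-P\,\delta P^*\big)+\e\,D_zG(Z,E)\,\delta Z-2\e^4\langle M,\delta M\rangle.
\end{equation}
Since $|\delta Z|\le|\delta P|\le C\e|\delta M|$, the right side is $S(\sL(\delta M))+O(\e|\delta M|)$. So $D\Phi_\e(M)$ is positive.

Suppose first that $|Z(M')|\le3R$. By the concavity of $G$ in $E$ and Taylor's formula in $z$,
\begin{align*}
G(Z+\delta Z,E+\delta E)&\le G(Z+\delta Z,E)+D_EG(Z+\delta Z,E)\,\delta E\\
&\le G(Z,E)+D_zG(Z,E)\,\delta Z+D_EG(Z,E)\,\delta E+C|\delta Z|^2+C|\delta Z||\delta E|.
\end{align*}
As $E(\cdot)$ is quadratic, we have $\delta E=DE(M)(\delta M)-\e^{-1}\delta P\,\delta P^*$. Hence, for small $\e$,
\begin{align*}
\Phi_\e(M')&-\Phi_\e(M)-D\Phi_\e(M)(\delta M)\\
&\le C|\delta P|^2+C|\delta P||\delta E|-\frac c\e|\delta P|^2-\sqrt\e\,|\delta E|^2-\e^3|\delta M|^2\le-\e^3|\delta M|^2.
\end{align*}
This shows that $D^2\Phi_\e(M)<0$. Since $\Phi_\e=0$ on $D^2u_\e(\T_{2R})$, it also gives condition (iii) of Definition \ref{def-loc} for $M'\in D^2u_\e(\T_{2R})$.

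Next, let $M'=D^2u_\e(z',\omega')$ with $|z'|\ge2R$, and let $m'=m(z')$. The factor $\psi(\e^2z')$ differs from $1$ only if $|z'|\ge\e^{-2}$, and then $\e^{-1}|z'|^3\le\e|z'|^4$. So \eqref{chain} and \eqref{ue} give
$$M'=\big(\e^{-1}D^2h_0+D^2h_1\big)(z',\omega')+O(\e|z'|^4).$$
It follows that
$$\sL(M')=m'm'^*+O(\e|z'|^4),\qquad P(M')=m'+O(\e|z'|^4),\qquad |M'|\le C\e^{-1}|z'|^4.$$
We also have $\sL(M)=mm^*+O(\e)$ and $P=m+O(\e)$. Inserting these in \eqref{dPhi}, and using $|m'-m|\ge|z'^2-z^2|\ge\frac34|z'|^2$, we find
$$\e\,D\Phi_\e(M)(M'-M)=S\big((m'-m)(m'-m)^*\big)+O(\e|z'|^4)\ge(c-C\e)|z'|^4>0.$$
This completes the proof of (iii). It also shows that $M$ does not belong to the compact set $D^2u_\e(\{2R\le|z|\le\rho\})$. Thus all points of $D^2u_\e(\T_\rho)$ near $M$ lie in $D^2u_\e(\T_{2R})$, and (i) follows.
\end{proof}

\subsection{Matching and proof of Theorem \ref{thm-1}}

It remains to check that Lemma \ref{out} covers all points which are not covered by Lemma \ref{in}.

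\begin{lemma}\label{match}
Let $R$ be large, and then let $\e$ be small. For each $p=(z_0,\omega_0)\in\T$ with $|z_0|\ge R$, the map $D^2u_\e$ is an immersion at $p$, and there is a positive functional $\A$ such that $\A(D^2u_\e)$ has a strict global minimum at $p$, with positive definite Hessian. Moreover, $\A(D^2u_\e(p)+D^2q_\rho)>0$ for all $\rho\ge|z_0|$.
\end{lemma}

\begin{proof}
Let $r=|z_0|$. Represent $p$ by $(x_0,y_0)$ with $|x_0|=1$, and let $T(x,y)=(x_0x,y_0y)$. Then $r^{-4}q_\rho\circ T=q_{\rho/r}$, and
$$r^{-4}u_\e\circ T=h_1+\tfrac23\re(\kappa y^3/x)+f_1+f_2,\qquad \kappa=\frac{y_0^3}{\e r^4x_0},\qquad|\kappa|=\frac1{\e r},$$
where
$$f_1=\big(\psi(\e^2rz)-1\big)\tfrac23\re(\kappa y^3/x),\qquad f_2=\e r^{-4}\psi\Big(\frac{rz}{2R}\Big)\,(h_*+v+w_\e)\circ T.$$
A linear change of variables preserves the positivity of functionals. By Lemma \ref{out}, it is therefore enough to verify \eqref{small}, with $c_0/2$ in place of $c_0$, for $f_1$ and for $f_2$.

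On the support of $f_1$ we have $\e^2r|z|\ge1$, that is, $|\kappa|\le\e|z|$. The $j$-th derivatives of $\psi(\e^2rz)$ are bounded by $C|z|^{-j}$, and $y^3/x=|x|^2\omega z^3$. So \eqref{chain} gives $|D^2f_1|\le C\e(1+|z|^4)$, with an absolute constant. If the support meets $\{|z-1|\le1/2\}$, then $|\kappa|\le2\e$, so $\tau\ge1/2$, and the $C^4$ norm of $f_1$ on that set is at most $C\e$.

For $f_2$ we have $|D^2f_2|\le C(R)\e r^{-2}$ on $\T$. Its support meets $\{|z-1|\le1/2\}$ only if $r\le8R$. In that case $\tau=\e r/(1+\e r)\ge\e r/2$. For large $R$, Proposition \ref{corr}(ii) shows that
$$r^{-4}(h_*+v)\circ T=|g|^2U(t+\log r,\theta+\theta_0)\quad\text{on }\{|z-1|\le1/2\},$$
for some angle $\theta_0$. Hence
$$\|f_2\|_{C^4(\{|z-1|\le1/2\})}\le C_1\e r^{1/2}+C(R)\,\e\,\|w_\e\|_{C^4(\T_{5R})},$$
where $C_1$ does not depend on $R$. We first fix $R$ so that $C_1R^{-1/2}\le c_0/8$. For small $\e$, the right side is then at most $c_0\e r/4\le c_0\tau/2$.
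\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-1}]
We fix $R$ and $\e$ so that Lemmas \ref{in} and \ref{match} hold. By \eqref{ue},
$$u_\e+q_\rho=|x|^2\Big((\rho^2-|z|^2)^2+V_\e(z,\omega)\Big),$$
where $V_\e$ is smooth, compactly supported, and independent of $\rho$. We choose $\rho\ge2R$ so large that $V_\e$ is supported in $\T_{\rho/2}$, that $|V_\e|\le\rho^4/2$, and that
$$D\Phi_\e(M)(M+D^2q_\rho)>0\quad\text{for all }M\in D^2u_\e(\T_R).$$
The last condition holds for large $\rho$ because the functionals $D\Phi_\e(M)$ form a compact set of positive functionals, and $\rho^{-4}D^2q_\rho\to D^2|x|^2\ge0$. The first two conditions give $u_\e+q_\rho>0$ for $|z|<\rho$.

By Lemmas \ref{in}, \ref{match} and \ref{imm}, the compact set $\K=D^2u_\e(\T_\rho)$ satisfies all the hypotheses of Proposition \ref{glue}, with $M_0=D^2q_\rho$. Let $F_0$ be the resulting operator. With $T(x,y)=(x,\rho y)$, we define
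$$u=\left\{\begin{array}{ll}\rho^{-4}(u_\e+q_\rho)\circ T&\text{ if }|y|<|x|,\\0&\text{ if }|y|\ge|x|,\end{array}\right.\qquad
F_1(M)=F_0\big(\rho^4T^{-1}MT^{-1}-D^2q_\rho\big).$$
The function $u$ is homogeneous of degree two, it is positive exactly in $\{|y|<|x|\}$, and it equals \eqref{profile} for $|y|\ge|x|/2>0$. It is smooth in $\overline{\Omega(u)}\setminus\{0\}$, and it vanishes with its gradient on $\Gamma(u)$. Hence $u\in C^{1,1}(\R^4)$.

Let $\K_1$ be the closure of $D^2u(\Omega(u))$. The operator $F_1$ satisfies (F2)--(F4), and on $\K_1$ we have $F_1(M)=0$ and $DF_1(M)(M)>0$. By concavity, $F_1(0)\le-DF_1(M)(M)<0$ for $M\in\K_1$. Thus
$$F=1+\frac{F_1}{|F_1(0)|}$$
satisfies (F1)--(F4), and $F(D^2u)=\chi_{\{u>0\}}$ off $\Gamma(u)$.

Finally, for $M\in\K_1$ let $A_M$ be the positive definite matrix which represents the functional $DF_1(M)/DF_1(M)(M)$. By concavity, $\tr(A_MM')\ge1$ for all $M'\in\K_1$, with equality for $M'=M$. So the compact set $\mathfrak A=\{A_M:M\in\K_1\}$ has the stated property.
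\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-1}]
We extend $u$ to $\R^4\times\R^{n-4}$ independently of the new variables. We replace $F$ by $F(M')+\sum_{i>4}M_{ii}$, where $M'$ is the upper left $4\times4$ block of $M$. The free boundary is smooth off $\{0\}\times\R^{n-4}$, and the isometry which exchanges $x$ and $y$ fixes this subspace and exchanges $\Lambda(u)$ with $\overline{\Omega(u)}$. So the density is $1/2$ at every free boundary point. Starting from $X\in\Gamma(u)$ and increasing $|y|$ by $r/2$, we reach the center of a ball of radius $r/4$ contained in $\Lambda(u)\cap B_r(X)$. Thus $\delta_r(u,X)\ge1/2$. The set $\Lambda(u)$ is not convex, and $u$ is its own blowup at every point of $\{0\}\times\R^{n-4}$. This proves (i), and (ii) follows from \eqref{flip}.
\end{proof}

\section{Classification of Homogeneous Solutions in Dimension Three}\label{sec-3d}

In this section, we prove Theorem \ref{thm-2}. By adding variables as above, we may assume $n=3$. We follow the usual blowup proof of the convexity of global solutions, see \cite{PSU}. In place of the supersolution property of $\partial_{ee}u$, we use the fact that homogeneous equations in $\R^3$ are essentially planar. This observation underlies the rigidity theorem of Han, Nadirashvili and Yuan \cite{HNY}.

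\subsection{Convexity}

\begin{lemma}\label{minp}
Let $O\subset\R^3$ be open and connected, and let $Y(X)=Y_0+dX$, $d\ge0$, have no zero in $O$. Let $w$ be a smooth solution in $O$ of an elliptic equation $a^{ij}w_{ij}=0$ with smooth coefficients, and suppose that $D^2w\,Y=0$. If $\partial_ew$ attains its minimum over $O$, then it is constant.
\end{lemma}

\begin{proof}
After a translation and the subtraction of an affine function, the minimum is at $0$, $w(0)=0$ and $\nabla w(0)=0$. We may assume $w\not\equiv0$. By strong unique continuation \cite{Aro}, the Taylor series of $w$ begins with a nonzero homogeneous polynomial $P$ of degree $k\ge2$. It satisfies $a^{ij}(0)P_{ij}=0$, $\partial_{Y(0)}P=0$ and $\partial_eP\ge0$. The strong maximum principle gives $\partial_eP=0$. Since $P$ cannot be a function of one variable, $Y(0)=se$ with $s\ne0$.

The function $Y\cdot\nabla w-dw$ has gradient $D^2w\,Y=0$, so it vanishes. Thus
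$$s\,\partial_ew=d\,(w-X\cdot\nabla w)=d(1-k)P+O(|X|^{k+1}).$$
As $P$ changes sign and $\partial_ew$ does not, we get $d=0$, and so $\partial_ew\equiv0$.
\end{proof}

\begin{lemma}\label{conv}
If $F$ satisfies (F1)--(F4), then every homogeneous solution $u$ of \eqref{OP} in $\R^3$ is convex.
\end{lemma}

\begin{proof}
A $C^{1,1}$ function which solves $F(D^2u)=1$ almost everywhere is a viscosity solution \cite{Lio}. By the Evans--Krylov and Schauder estimates \cite{CC}, $u$ is therefore smooth in $\Omega(u)$. Since $D^2u=0$ almost everywhere in $\Lambda(u)$, it is enough to exclude that $-\mu:=\inf_{\Omega(u)}\partial_{ee}u<0$ for a unit vector $e$.

Take a minimizing sequence $X_k\in\Omega(u)$ with $|X_k|=1$, and let
$$d_k=\dist(X_k,\Lambda(u))\le1,\qquad u_k(X)=d_k^{-2}u(X_k+d_kX).$$
The Hessians of the $u_k$ are uniformly bounded, and each $u_k$ vanishes with its gradient at a point of $\partial B_1$. Along a subsequence, $X_k\to Y_0$, $d_k\to d$, and $u_k\to U\ge0$ in $C^1_{loc}(\R^3)$. The convergence is locally smooth in $O=B_1\cup\{U>0\}$. In $O$ we have $F(D^2U)=1$ and $\partial_{ee}U\ge-\mu=\partial_{ee}U(0)$. The homogeneity of $u$ gives $D^2(\partial_eU)(Y_0+dX)=0$ there. The field $Y_0+dX$ can vanish only at $-Y_0/d$, which lies outside $B_1$ and is a zero of $U$. So Lemma \ref{minp} applies to $\partial_eU$, and $\partial_{ee}U\equiv-\mu$ in the component of $O$ containing $0$.

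Consider the maximal interval of values $t$, containing $0$, with $te\in O$. On it, $U(te)$ is nonnegative and has second derivative $-\mu$, so the interval is bounded. At both endpoints $U=0$, and hence $\nabla U=0$. This contradicts strict concavity.
\end{proof}

\subsection{Proof of Theorem \ref{thm-2}}

We use the boundary Harnack inequality in the following form, see \cite{DS}. Let $\Omega$ be the epigraph of a Lipschitz function, with $0\in\partial\Omega$. If two positive solutions in $\Omega$ of a uniformly elliptic equation $a^{ij}w_{ij}=0$ vanish continuously on $\partial\Omega$, then their ratio is bounded above and below by positive constants near $0$.

\begin{proof}[Proof of Theorem \ref{thm-2}]
By Lemma \ref{conv}, $\Lambda(u)$ is a closed convex cone, different from $\R^3$. If its interior is empty, then $F(D^2u)=1$ almost everywhere. In that case $u$ is $C^2$ at the origin, and by homogeneity it is a quadratic polynomial.

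Otherwise $\Omega(u)$ is a Lipschitz epigraph. Let $-e$ and $-e'$ be interior points of $\Lambda(u)$. Since $u(X-te)=0$ for large $t$, convexity gives $\partial_eu>0$ in $\Omega(u)$, and likewise $\partial_{e'}u>0$. Both functions solve the linearized equation and vanish on $\Gamma(u)$. Let $s=\inf_{\Omega(u)}\partial_{e'}u/\partial_eu$. If $\partial_{e'}u-s\,\partial_eu$ were not identically zero, it would be positive in $\Omega(u)$. It would then be at least $c\,\partial_eu$ near $0$, and hence everywhere by homogeneity, contrary to the definition of $s$. So $\partial_{e'}u$ is a constant multiple of $\partial_eu$ for an open set of vectors $e'$. Thus $u$ depends on one variable. Being homogeneous and zero on an open set, it is a half-space solution.
\end{proof}

\end{document}
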